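# Uniform generation of regular graphs of every degree in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that generates an exactly uniform d-regular graph on n vertices in expected time O(nd), for every d. This is optimal. Previously, linear time was known for d = O(n^{1/3}), and for d = o(√n) if the output was allowed to be only approximately uniform. We also generate exactly uniform graphs with prescribed degrees in expected linear time whenever the Δ largest degrees sum to at most a small constant fraction of the total degree M, where Δ is the maximum degree. This extends the linear-time range from Δ = O(M^{1/4}) to a constant multiple of √M, and from power laws with exponent above 2.881 to all exponents above 2.

## 1. Introduction

All graphs are simple and labelled. For a degree sequence **d** = (d₁,…,dₙ), let M be its sum, Δ its maximum, and J(**d**) the sum of its Δ largest entries.

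### Previous results

Rejection sampling from the pairing model generates uniform regular graphs in linear time for bounded d. The main later results on fast exact generation are as follows.

| Source | Range | Expected time |
|---|---|---|
| McKay–Wormald [18] | regular, d = O(n^{1/3}) | O(nd³) |
| Gao–Wormald [8] | regular, d = o(√n) | O(nd³) |
| Arman–Gao–Wormald [2] | regular, d = o(√n) | O(nd + d⁴) |
| Arman–Gao–Wormald [2] | Δ⁴ = O(M) | O(M) |
| Arman–Gao–Wormald [2], improving [9] | power law, exponent above 2.881… | O(n) |

The fast *asymptotically* uniform samplers [3, 8, 22] are also analysed only within the range d = o(√n). Markov chains reach all d in polynomial time, starting with Jerrum and Sinclair [14], and rapid mixing can be converted into exact sampling [10]. Fu, Qin and Wang [5] recently proved rapid mixing of the switch chain for all bipartite degree sequences. A preprint of OpenAI [20] announces a mixing bound of 2n⁸ and an expected polynomial-time exact sampler for all degree sequences. Robertson [21] obtains mixing time O(Δ²M log M) when M ≥ CΔ⁸. To our knowledge, no near-linear-time sampler, exact or approximate, was known for √n ≤ d ≤ n/2.

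### New results

We use a RAM with words of Θ(log n) bits and a source of uniformly random words. No unit-cost real arithmetic is assumed.

**Theorem 1.** *There is an algorithm that, given n and 1 ≤ d ≤ n−1 with nd even, outputs an exactly uniform d-regular graph on [n] in expected time O(nd). The implied constant is absolute.*

The second theorem allows irregular degrees and forbidden edges. An *instance* I = (r,F) consists of a vector r of nonnegative integers indexed by [n] and a graph F on [n]. Let Ω(I) be the set of graphs with degree sequence r and no edge in F. Call I *feasible* if Ω(I) is nonempty, and call a vertex u *active* if r_u > 0. Write F(u) for the neighbourhood of u in F, and r(S) = Σ_{v∈S} r_v. The *load* of I is

$$\Lambda(I)=\max\{\,r(\{u\}\cup F(u)\cup S): u\text{ active},\ |S|\le r_u\,\}.$$

**Theorem 2.** *There are an absolute constant c > 0 and an algorithm that, given a feasible instance (**d**,F) of load at most cM, outputs an exactly uniform element of Ω(**d**,F) in expected time O(n + M + |F|).*

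**Corollary 3.** *In each of the following cases, provided the required graphs exist, they can be generated exactly uniformly in the stated expected time.*

1. *Positive degree sequences with J(**d**) ≤ cM/2, and in particular those with Δ² ≤ cM/2: time O(M).*
2. *Positive degree sequences with at most Kn·i^{1−γ} entries of size at least i for every i, where K and γ > 2 are fixed: time O(n).*
3. *Spanning d-regular subgraphs of a graph whose complement is given and has maximum degree D, where d + D + 1 ≤ cn: time O(n(d + D)).*

*Proof.* In case 1 the load is at most 2J ≤ 2Δ². In case 2 the i-th largest degree is at most (Kn/i)^{1/(γ−1)}. Hence n ≤ M = O(n), Δ = o(n), and J = O(n(Δ/n)^{(γ−2)/(γ−1)}) = o(n). So case 1 applies for large n, and bounded n is handled by enumeration. In case 3 the load is at most d(d + D + 1). ∎

For comparison with case 3, the exact samplers of Gao and Greenhill [6] require (d+D)dD = o(n), or a regular host graph and d² + D² = o(n).

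Our constants are very large, and we do not claim that the algorithms are practical as written.

### Methods

Earlier switching algorithms restart whenever a step is rejected, so the sum of all their rejection probabilities must be bounded. The algorithm for Theorem 2 never restarts. It adds edges one at a time with exactly the right probabilities. A switching identity expresses each probability through others of the same kind, and we turn this identity into a subcritical recursive coin-tossing procedure.

Gao and Ohapkin [7] used switchings and the parameter J to estimate edge probabilities, and Liebenau and Wormald [17] used recursions between edge probabilities for enumeration. Subcritical recursion for perfect sampling comes from Anand and Jerrum [1]. He, Wang and Yin [11] combined it with Bernoulli factories.

Theorem 2 covers regular graphs with d + 1 ≤ cn. For denser graphs we add one vertex at a time, using the McKay–Wormald enumeration formula [19] as an upper bound in a sequential rejection scheme. This follows the pattern of Huber [12], with proposals close to those of Chen, Diaconis, Holmes and Liu [4]. The scheme misses some graphs, and a random relabelling restores them with exactly the right probability.

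The only results quoted without proof are standard inequalities and the asymptotic number of dense regular graphs.

## 2. Coins

A *θ-coin* is a procedure that returns heads with probability θ, independently on each call. If θ can be computed to b bits in time T·b^{O(1)}, then a θ-coin can be tossed in expected time O(T). To do so, compare θ with a uniform real whose bits are revealed as needed. Precision b is required with probability O(2^{−b}).

We also need to multiply an unknown bias by a constant. The following is a version of Huber's Bernoulli factory [13].

**Lemma 4.** *Fix an integer C ≥ 2. Given a θ-coin with unknown θ ≤ 1/(4C), one can toss a Cθ-coin using O_C(1) tosses and O_C(1) other operations in expectation.*

*Proof.* Put C_j = C(2 − 1/j), so that C₁ = C and C_jθ ≤ 1/2. The algorithm has a state (j,i), initially (1,1), and repeats the following.

- If i = 0, output heads.
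- If 0 < i < j³, toss the θ-coin. On heads, replace i by i−1. On tails, replace it by i−1+g, where P(g = t) = (C_j−1)C_j^{−t} for t ≥ 1.
- If i ≥ j³, move to (j+1,i) with probability (C_j/C_{j+1})^i, and otherwise output tails.

Give state (j,i) the value (C_jθ)^i, and give the output tails the value 0. Since θ + (1−θ)E[(C_jθ)^g] = C_jθ, the value is a bounded martingale.

While j is fixed, i is a random walk with drift (1−C_jθ)/(C_j−1) ≥ 1/(4C) and geometric overshoot. So stage j takes O_C(j³) steps in expectation. The probability of passing stage j is at most (C_j/C_{j+1})^{j³} = e^{−Ω(j)}. The expected work is therefore O_C(1), and optional stopping gives P(heads) = Cθ. ∎

## 3. Proof of Theorem 2

For an instance I = (r,F), put R = Σ r_v. A pair xy is *allowed* if x and y are distinct active vertices and xy ∉ F. For an allowed pair e = xy, form I−e by decreasing r_x and r_y by one and adding e to F. Deleting e is a bijection from {G ∈ Ω(I) : e ∈ G} to Ω(I−e). Moreover,

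$$\Lambda(I-e)\le \Lambda(I), \tag{1}$$

because the new forbidden neighbour of x or y can be included in the set S in the definition of Λ(I).

For feasible I, let G be uniform in Ω(I). For allowed uv define

$$p_I(uv)=\mathbb P(uv\in G),\qquad q_I(uv)=\frac{r_ur_v}{R-2+r_ur_v},\qquad \psi_I(uv)=\frac{p_I(uv)}{2q_I(uv)}.$$

The definition of q_I does not require feasibility.

We store F in a hash table and in adjacency lists. We also keep an array containing r_v copies of each vertex v, with pointers to the copies. In O(1) expected time we can then draw v with probability r_v/R, test whether a pair is allowed, and pass from I to I−e or back.

**Lemma 5.** *The number |Ω(I)| can be computed in time O(3^R) and space polynomial in R.*

*Proof.* Let P(z) be the elementary symmetric polynomial of degree R/2 in the products z_xz_y over allowed pairs xy. It is homogeneous of degree R, and |Ω(I)| is its coefficient of ∏ z_v^{r_v}. Taking r_v finite differences in each variable z_v kills every other monomial. Thus

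$$|\Omega(I)|\prod_v r_v!=\sum_{0\le z\le r}(-1)^{R-\sum z_v}\,P(z)\prod_v\binom{r_v}{z_v}.$$

There are at most 2^R terms, each computable in time polynomial in R. ∎

### 3.1 An exact switching identity

Fix a feasible I and an allowed pair uv, and write p = p_I(uv) and q = q_I(uv). Call a pair *open* if it is allowed and different from uv. For ordered pairs (x,y) of active vertices, possibly equal, consider the following six patterns.

| i | sign s_i | condition on (x,y) | list H_i |
|---|---|---|---|
| 1 | + | xy open; at least one of ux, vy not open | uv, xy |
| 2 | + | ux, vy, xy open | uv, xy, ux |
| 3 | + | ux, vy, xy open | uv, xy, vy |
| 4 | − | ux, vy, xy open | ux, vy, xy |
| 5 | − | ux, vy open; xy not open | ux, vy |
| 6 | + | ux, vy open; xy not open | ux, vy, uv |

Under condition i, the pairs in H_i are distinct. Put

$$\tau_i=\frac1{r_ur_v}\sum_{(x,y)\text{ satisfying condition }i}\mathbb P(H_i\subseteq G).$$

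**Lemma 6.** *We have p/q = 1 + Σ s_iτ_i. If Λ(I) ≤ R/4, then ψ_I(uv) ≤ 1.*

*Proof.* A *switching* chooses (x,y) with ux, vy and xy all open. It turns a graph containing uv and xy, but neither ux nor vy, into the graph with these four statuses reversed. This preserves Ω(I). We count switchings in two ways and divide by |Ω(I)|. Let Z be the sum of P(uv, xy, ux, vy ∈ G) over all such (x,y).

A graph containing uv has R−2 oriented edges (x,y) with xy open. Removing those that give no switching, by inclusion–exclusion, yields the count

$$(R-2)p-r_ur_v(\tau_1+\tau_2+\tau_3)+Z.$$

A graph not containing uv has r_ur_v pairs (x,y) with ux, vy ∈ G. Removing those for which xy is not open, or is an edge, yields the count

$$r_ur_v(1-p)-r_ur_v(\tau_5-\tau_6)-(r_ur_v\tau_4-Z).$$

Equating the two counts proves the identity.

If uv ∈ G, every oriented edge (x,y) with x ∉ {u} ∪ F(u) ∪ N_G(u) and y ∉ {v} ∪ F(v) ∪ N_G(v) gives a switching. There are at least R − 2Λ(I) of these. Hence (R − 2Λ(I))p ≤ r_ur_v(1−p), which gives p ≤ 2q when Λ(I) ≤ R/4. ∎

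For a list H = (e₁,…,e_h), put I₀ = I and I_j = I_{j−1} − e_j. Define

$$E(H)=\prod_{j=1}^h 2q_{I_{j-1}}(e_j),$$

with E(H) = 0 if some e_j is not allowed in I_{j−1}. By successive conditioning,

$$\mathbb P(H\subseteq G)=E(H)\prod_{j=1}^h\psi_{I_{j-1}}(e_j), \tag{2}$$

where the product is read as zero as soon as a factor is zero. Set

$$a_i(x,y)=\frac{R^2\,E(H_i)}{64\,r_ur_vr_xr_y}$$

if condition i holds, and a_i(x,y) = 0 otherwise. This is a ratio of O(log n)-bit integers and is computable in O(1) expected time.

**Lemma 7.** *Suppose R ≥ 12. Then a_i(x,y) ≤ 1. If x and y are drawn independently with probabilities r_x/R and r_y/R, then the expectation of a_i(x,y) is at most 6Λ(I)/R.*

*Proof.* Let w(ab) = min(1, r_ar_b/R). At most two edges are removed before any factor of E(H_i) is evaluated. The factor for a pair ab is therefore at most 2 min(1, r_ar_b/(R−6)) ≤ 4w(ab).

In every list, the first two factors have product at most 16r_ur_vr_xr_y/R². Thus a_i ≤ 1, and a_i ≤ w(e₃) if the list has a third pair e₃. Let w̄ equal w on open pairs and 1 on all other pairs. Inspection of the table gives

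$$a_i(x,y)\le \bar w(ux)+\bar w(vy)+\bar w(xy).$$

It suffices to show that Σ_x r_x w̄(zx) ≤ 2Λ(I) for each active z. The active vertices x with zx not open lie in {z} ∪ F(z), with at most one exception. They contribute at most Λ(I). Also 0 ≤ w(zx) ≤ 1 and Σ_x w(zx) ≤ r_z, so

$$\sum_x r_xw(zx)\le\max_{|S|\le r_z}r(S)\le\Lambda(I).\qquad ∎$$

### 3.2 One edge in constant time

**Lemma 8.** *There is an absolute constant η > 0 such that, if I is feasible, Λ(I) ≤ ηR/2 and uv is allowed, then a ψ_I(uv)-coin can be tossed in O(1) expected time.*

*Proof.* We take η ≤ 10⁻⁴. Let R₀ be the degree sum of the instance at the initial call. Since its load is at least 1, R₀ ≥ 2/η. Define two mutually recursive procedures.

> **Edge(I, uv).** If R < R₀/2, compute ψ_I(uv) by Lemma 5 and toss that coin. Otherwise choose i uniformly from {1,…,6}. With probability 1/2 let B be heads. With the remaining probability obtain B by applying Lemma 4, with C = 384, to Trial_i(I, uv). Return B if s_i = +, and its opposite if s_i = −.
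>
> **Trial_i(I, uv).** Draw x and y as in Lemma 7. With probability 1 − a_i(x,y) return tails. Otherwise call Edge(I_{j−1}, e_j) for the pairs e_j of H_i in order, returning tails at the first tails. If all calls return heads, return heads.

By (1), every instance reached has load at most ηR₀/2. Its degree sum is at least R₀/2 − 4, so ψ ≤ 1 by Lemma 6. Trials are run only on instances with Λ ≤ ηR.

Suppose first that the recursive calls return coins with the correct biases. Then an edge is removed only if it has positive probability, so all calls are on feasible instances. By (2), Trial_i returns heads with probability τ_i/64. By Lemma 7 this is at most 6η ≤ 1/(4·384), so Lemma 4 applies and supplies a 6τ_i-coin. By Lemma 6, Edge returns heads with probability

$$\frac16\sum_{i=1}^6\frac{1+6s_i\tau_i}{2}=\psi_I(uv).$$

Let K₀ bound the expected number of tosses in Lemma 4 for C = 384. Each trial makes at most 3·6η direct calls to Edge in expectation. By Wald's identity, each call of Edge makes at most 18K₀η direct calls in expectation. Choose η so that 18K₀η ≤ 1/100.

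To justify the recursion, modify the algorithm by answering all calls at depth L with ideal coins. By induction the modified algorithm is correct. Its expected number of calls at depth t ≤ L is at most 100^{−t}, since each call uses fresh randomness. The true algorithm has the same execution unless a call at depth L occurs, which has probability at most 100^{−L}. Letting L → ∞ shows that the true algorithm halts almost surely and has the correct output distribution. By Fatou's lemma it satisfies the same bounds on the numbers of calls.

Apart from recursive calls and uses of Lemma 5, each call takes O(1) expected time. The degree sum falls by at most 4 per level, so Lemma 5 is used only at depths greater than R₀/8. Its total expected cost is

$$O(3^{R_0/2})\sum_{t>R_0/8}100^{-t}=O(1).\qquad ∎$$

**Lemma 9.** *If I is feasible, R > 0 and Λ(I) ≤ ηR/2, then in O(1) expected time one can draw an allowed pair e with probability p_I(e)/(R/2).*

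*Proof.* Draw u and v independently with probabilities r_u/R and r_v/R. If uv is allowed, then with probability (R−2)/(R−2+r_ur_v) toss a ψ_I(uv)-coin, and accept on heads. Repeat until a pair is accepted.

One round accepts the ordered pair (u,v) with probability (R−2)p_I(uv)/(2R²). The sum of p_I over ordered pairs is R, so a round succeeds with probability (R−2)/(2R) ≥ 1/3. ∎

### 3.3 The load stays small

Let m = M/2. Starting from (**d**,F), repeatedly draw e with probability p_I(e)/(R/2) and replace I by I−e. Since p_I(e) = |Ω(I−e)|/|Ω(I)|, the probabilities telescope. Every ordering of the edges of every G ∈ Ω(**d**,F) occurs with probability 1/(m!·|Ω(**d**,F)|). So the result is a uniform graph with its edges in uniformly random order.

Let I^{(k)} = (r,F_k) be the instance when k edges remain. Given G, the vector r is the degree sequence of k distinct random edges f₁,…,f_k of G, and F_k ⊆ F ∪ G. Put ε = η/8.

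**Lemma 10.** *If c ≤ ε/4 is a sufficiently small absolute constant, then for 16/ε ≤ k ≤ m,*

$$\mathbb P\big(\Lambda(I^{(k)})>\varepsilon k\big)\le 32^{-k}.$$

*Proof.* If k ≥ m/2, then (1) gives Λ(I^{(k)}) ≤ 2cm ≤ εk. So assume k < m/2, and condition on G. Order the two ends of each f_i by label, giving 2k indexed ends.

Suppose that u and S witness Λ(I^{(k)}) > εk. We may assume that all vertices of S are active. If r_u > εk/4, replace S by the empty set. Put

$$Y=\{u\}\cup F(u)\cup N_G(u)\cup S.$$

Since |S| ≤ d_u = |N_G(u)|, we have **d**(Y) ≤ 2Λ(**d**,F) ≤ 4cm.

Mark one indexed end at u and one at each vertex of S. We claim that at least εk/4 − 1 of the edges f_i meet Y and have no marked end. If r_u > εk/4, the edges at u suffice. Otherwise more than εk/2 of the edges meet Y, and at most εk/4 + 1 have a marked end. This proves the claim, so we can select t = ⌈εk/8⌉ such edges.

There are at most 2k·4^k·2^k ≤ 16^k ways to specify the end that names u, the ends that name S, and the indices of the selected edges. Fix one specification. First expose the edges with marked ends, which determines Y. If **d**(Y) ≤ 4cm, each selected edge in turn meets Y with conditional probability at most 4cm/(m−k) ≤ 8c. The probability in the lemma is therefore at most 16^k(8c)^{εk/8}, which is at most 32^{−k} for small c. ∎

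### 3.4 The algorithm

We run the process of Section 3.3 with checkpoints at k = m, ⌊m/2⌋, ⌊m/4⌋, …, 1. At a checkpoint, put α = k/m and X = {v : r_v > 2αd_v}, and compute

$$\widehat\Lambda=4ck+2J(r)+\max_{u\text{ active}}r(F_k(u)\cap X).$$

For active u we have r(F_k(u)∖X) ≤ 2α·**d**(F(u) ∪ N_G(u)) ≤ 4ck. Also r({u} ∪ S) ≤ 2J(r) whenever |S| ≤ r_u, and J(r) ≤ Λ(I^{(k)}). Hence

$$\Lambda(I^{(k)})\le\widehat\Lambda\le4ck+3\Lambda(I^{(k)}). \tag{3}$$

If $\widehat\Lambda\le\eta k/2$, use Lemma 9 until ⌊k/2⌋ edges remain. This is valid by (1) and (3), because R ≥ k at each of these steps. Otherwise perform all remaining steps by computing their probabilities with Lemma 5, in expected time O(16^k).

Every step has the prescribed distribution, so the output is exactly uniform. There are three costs to bound.

- The uses of Lemma 9 cost O(m) in expectation.
- By (3), a failed test implies Λ(I^{(k)}) > εk. By Lemma 10, failed tests cost O(1) + Σ_k O(16^k)·32^{−k} = O(1) in expectation.
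- At a checkpoint, X and J(r) can be found in time O(k), using counting sort. The maximum in $\widehat\Lambda$ is found by scanning the F_k-adjacency list of each v ∈ X, at cost O(d_v + |F(v)|).

For the last cost, r_v is hypergeometric with mean αd_v and variance at most αd_v. The inequalities of Markov and Chebyshev give P(v ∈ X) ≤ min(αd_v, 1/(αd_v)). Since α at least halves between checkpoints, these probabilities sum to O(1) for each v.

Including initialisation, the total expected time is O(n + M + |F|). This proves Theorem 2. ∎

## 4. Proof of Theorem 1

If d > (n−1)/2, generate an (n−1−d)-regular graph and take its complement in time O(n²) = O(nd). If d + 1 ≤ cn, the load d(d+1) is at most cM and Theorem 2 applies. We may therefore assume that

$$p:=\frac d{n-1}\in[c/2,\,1/2],$$

and we must achieve expected time O(n²).

Put σ = p(1−p). The notation Õ hides constants and powers of log k, uniformly in p. Let k₀ be a sufficiently large absolute constant. We assume n > k₀, since bounded n is handled by Lemma 5.

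### 4.1 Good graphs and a potential

An integer sequence r = (r₁,…,r_k) is *balanced* if |r_i − p(k−1)| ≤ √k log k for all i. A d-regular graph on [n] is *good* if its induced subgraph on [k] has a balanced degree sequence for every k₀ ≤ k ≤ n. Let a(G) be the probability that a uniformly random relabelling of G is good.

**Lemma 11.** *Every d-regular graph G satisfies a(G) ≥ 7/8. In particular, at least 7/8 of all d-regular graphs are good.*

*Proof.* After relabelling, the degree of a given vertex of [k] within [k] is hypergeometric, with k−1 draws and mean p(k−1). By Hoeffding's inequality,

$$1-a(G)\le\sum_{k\ge k_0}2k\,e^{-2\log^2k}\le 1/8.$$

The second assertion follows by averaging over G. ∎

Let φ(λ) = λ log λ + (1−λ) log(1−λ). For a sequence r of length k, define

$$\lambda(r)=\frac{\sum r_i}{k(k-1)},\qquad V(r)=\frac{\sum\big(r_i-\lambda(r)(k-1)\big)^2}{\sigma k^2},$$

$$U(r)=\exp\!\Big(\tbinom k2\varphi(\lambda(r))-\tfrac14V(r)^2\Big)\prod_{i=1}^k\binom{k-1}{r_i}.$$

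McKay and Wormald [19] proved that, uniformly for p bounded away from 0 and 1 and nd even,

$$\#\{d\text{-regular graphs on }[n]\}=(\sqrt2\,e^{1/4}+o(1))\,U(d,\dots,d). \tag{4}$$

Fix a balanced r of length k > k₀. Write ℓ = k−1, j = r_k, λ = λ(r) and V = V(r). For a j-element set S ⊆ [ℓ], let r^S be the sequence (r_i − 1_{i∈S})_{i≤ℓ}. These are the degrees that remain after joining vertex k to S. Define

$$Q(S)=\frac{U(r^S)}{U(r)}\exp\!\Big(\tfrac14\big(V(r^S)-V\big)^2\Big),\qquad T(r)=\sum_{|S|=j}Q(S).$$

The exponential factor gives Q a product form. To see this, put

$$x=j-\lambda\ell,\qquad p_i=\frac{r_i}{\ell},\qquad y_i=r_i-\frac1\ell\sum_{h\le\ell}r_h\qquad(i\le\ell).$$

Direct calculation gives

$$\sum y_i=0,\qquad p_i=\lambda-\frac{x}{\ell^2}+\frac{y_i}{\ell},\qquad \sum y_i^2=\sigma k^2V-x^2\Big(1+\frac1\ell\Big), \tag{5}$$

$$V(r^S)=W-\frac{2}{\sigma\ell^2}\sum_{i\in S}y_i,\qquad\text{where } W=\frac{\sum y_i^2+j(1-j/\ell)}{\sigma\ell^2}.$$

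Also λ(r^S) equals $\lambda':=\lambda-x/\binom\ell2$ for every S. With t = V/(σℓ²) and $K=\exp\big(\binom\ell2\varphi(\lambda')-\binom k2\varphi(\lambda)\big)$, we obtain

$$Q(S)=K\binom{\ell}{j}^{-1}e^{-V(W-V)/2}\prod_{i\in S}p_ie^{ty_i}\prod_{i\in[\ell]\setminus S}(1-p_i). \tag{6}$$

The next lemma says that U satisfies the recurrence for counting graphs, in this modified form, with an error that is summable over k.

**Lemma 12.** *Uniformly for balanced r of length k, T(r) = 1 + Õ(k^{−3/2}).*

*Proof.* Balance implies that x and y_i are Õ(√k), and that λ, j/ℓ and p_i all equal p + Õ(k^{−1/2}). Put z = x/√(σk). Then V and z are Õ(1), and ty_i = Õ(k^{−3/2}).

Let D_i = 1 − p_i + p_ie^{ty_i} and π_i = p_ie^{ty_i}/D_i. Let μ be the average of the π_i, and put δ_i = π_i − μ. Since π_i = p_i + σty_i + Õ(k^{−2}), equation (5) gives

$$\mu=\lambda-\frac{x}{\ell^2}+\tilde O(k^{-2}),\qquad \delta_i=\frac{y_i}\ell+\tilde O(k^{-3/2}),\qquad \sum\delta_i^2=\sigma V+\tilde O(k^{-1}). \tag{7}$$

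Let Y be a sum of independent Bernoulli variables with means π₁,…,π_ℓ, and put $b=\binom\ell j\mu^j(1-\mu)^{\ell-j}$. By (6),

$$T(r)=\big[K\mu^j(1-\mu)^{\ell-j}\big]\cdot e^{-V(W-V)/2}\cdot\prod_iD_i\cdot\frac{\mathbb P(Y=j)}{b}. \tag{8}$$

We estimate the four factors.

*First factor.* Let s = λ(1−λ). Taylor expansion at λ gives

$$\log K=-\ell\varphi(\lambda)-x\varphi'(\lambda)+\frac{x^2}{s\ell(\ell-1)}+\tilde O(k^{-2}),$$

$$j\log\mu+(\ell-j)\log(1-\mu)=\ell\varphi(\lambda)+x\varphi'(\lambda)+\frac{x(\mu-\lambda)}{s}+\tilde O(k^{-2}).$$

By (7), the sum of these two expressions is Õ(k^{−3/2}).

*Second factor.* By (5), W − V = (2V + 1 − z²)/k + Õ(k^{−3/2}). So the logarithm of this factor is

$$-\frac{V^2}{k}-\frac{V(1-z^2)}{2k}+\tilde O(k^{-3/2}). \tag{9}$$

*Third factor.* We have log D_i = tp_iy_i + Õ(k^{−3}). By (5),

$$\sum\log D_i=\frac t\ell\sum y_i^2+\tilde O(k^{-2})=\frac{V^2}{k}+\tilde O(k^{-2}). \tag{10}$$

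*Fourth factor.* Let f(ζ) = ∏(1 + π_i(ζ−1)) and g(ζ) = 1 + μ(ζ−1). Then P(Y = j) and b are the coefficients of ζ^j in f and g^ℓ. Choose ρ > 0 with μρ/g(ρ) = j/ℓ. Then ρ = 1 + Õ(k^{−1/2}), and Stirling's formula gives b = Θ(k^{−1/2})·g(ρ)^ℓρ^{−j}. On the circle ζ = ρe^{iθ}, |θ| ≤ π, consider

$$\mathcal E(\zeta)=f(\zeta)-g(\zeta)^\ell+\tfrac12\Big(\sum\delta_i^2\Big)(\zeta-1)^2g(\zeta)^{\ell-2}.$$

Suppose |θ| ≤ k^{−1/2} log k. We have f = g^ℓ∏(1 + δ_i(ζ−1)/g), where the numbers δ_i(ζ−1)/g are Õ(1/k) and sum to zero. Expanding the logarithm of the product gives |𝓔(ζ)| = Õ(k^{−2})·g(ρ)^ℓ.

For the other θ, use the bound |1 + a(ζ−1)| ≤ (1 + a(ρ−1))e^{−Ω(θ²)}, valid for a bounded away from 0 and 1. Since f(ρ) ≤ g(ρ)^ℓ by the AM–GM inequality, this gives |𝓔(ζ)| ≤ e^{−Ω(log²k)}·g(ρ)^ℓ.

By Cauchy's formula, the coefficient of ζ^j in 𝓔 is therefore Õ(k^{−2})·b. Differentiating g^ℓ twice with respect to μ shows that the coefficient of ζ^j in (ζ−1)²g^{ℓ−2} is

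$$\frac{b}{\ell(\ell-1)}\left[\Big(\frac{j-\mu\ell}{\mu(1-\mu)}\Big)^2-\frac j{\mu^2}-\frac{\ell-j}{(1-\mu)^2}\right]=b\left[\frac{z^2-1}{\sigma k}+\tilde O(k^{-3/2})\right].$$

Together with (7), this yields

$$\log\frac{\mathbb P(Y=j)}b=\frac{V(1-z^2)}{2k}+\tilde O(k^{-3/2}). \tag{11}$$

The main terms in (9), (10) and (11) cancel, so (8) proves the lemma. ∎

We take k₀ large enough that |T(r) − 1| ≤ k^{−4/3} for all balanced r of length k > k₀.

### 4.2 Sampling good graphs

**Lemma 13.** *An exactly uniform good graph can be generated in expected time O(n²).*

*Proof.* An *attempt* starts with r = (d,…,d). For k = n, n−1, …, k₀+1 it performs the following steps.

1. Continue with probability T(r)/(1 + k^{−4/3}), and otherwise fail.
2. Draw S with probability Q(S)/T(r).
3. Fail if r^S is not balanced. Otherwise continue with probability exp(−(V(r^S) − V(r))²/4), and fail with the remaining probability.
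4. Join vertex k to S and replace r by r^S.

Let κ > 0 be an absolute constant with U(r) ≥ κ for all balanced r of length k₀. To finish the attempt, draw a uniform graph on [k₀] and fail unless its degree sequence is r. If it is, add its edges and output the result with probability κ/U(r).

For balanced r^S, one round moves from r to r^S with probability U(r^S)/((1 + k^{−4/3})U(r)). These probabilities telescope. An attempt outputs only good graphs, and it outputs each of them with probability

$$\frac{\kappa\,2^{-\binom{k_0}2}}{U(d,\dots,d)}\prod_{k=k_0+1}^n(1+k^{-4/3})^{-1}.$$

The product is bounded away from zero. By (4) and Lemma 11, an attempt succeeds with probability Ω(1). We repeat attempts until one succeeds. It remains to implement round k in expected time O(k), and only steps 1 and 2 need explanation.

*Step 1.* The required bias is at least 1 − 2k^{−4/3}. When comparing it with a uniform real, we therefore need to evaluate T(r) only with probability O(k^{−4/3}). By (6), T(r) is an explicit factor times a coefficient of ∏(1 − p_i + p_ie^{ty_i}ζ). This coefficient takes O(k²) additions and multiplications of positive numbers, so floating-point arithmetic gives B correct bits in time k²(B log k)^{O(1)}. The expected cost is Õ(k^{2/3}).

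*Step 2.* By (6), Q(S) is proportional to ∏_{i∈S} ω_i, where ω_i = e^{ty_i}p_i/(1−p_i) is an increasing function of r_i. Write ω_i/min_h ω_h = 1 + ξ_i, so that 0 ≤ ξ_i = Õ(k^{−1/2}). Put $N(a)=\binom{\ell-a}{j-a}$ for a ≤ j, and N(a) = 0 for a > j.

We draw A ⊆ [ℓ] with probability proportional to N(|A|)∏_{i∈A} ξ_i, and extend A uniformly to a j-element set S. The probability of S is then proportional to

$$\sum_{A\subseteq S}\prod_{i\in A}\xi_i=\prod_{i\in S}(1+\xi_i),$$

as required.

To draw A, note that the ratios ν_a = N(a+1)/N(a) = (j−a)/(ℓ−a) decrease for 0 ≤ a ≤ j. Let a₀ ≥ 0 be an integer within 1 of ν₀Σξ_i, so that a₀ = Õ(√k), and put ν = ν_{a₀}. Propose A by including each i independently with probability νξ_i/(1 + νξ_i). Accept it with probability

$$\frac{N(|A|)}{N(a_0)\,\nu^{|A|-a_0}},$$

and otherwise propose again. If |A| ≤ j, this probability is a product of factors ν_a/ν with a ≥ a₀, or of factors ν/ν_a with a < a₀. Each factor is a rational number in [0,1] and can be tossed separately. An accepted A has the required distribution.

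The proposed size |A| has mean a₀ + Õ(1) and variance Õ(√k). With probability 1 − o(1) it is within k^{1/3} of a₀, and the acceptance probability is then 1 − O(k^{−1/3}). So O(1) proposals suffice in expectation.

Finally, the ξ_i take only Õ(√k) distinct values. We can tabulate these values and the inclusion probabilities to within k^{−2} in time Õ(√k), and compute further bits only when a comparison needs them. Each proposal then costs O(k) in expectation. ∎

### 4.3 From good graphs to all graphs

Generate a uniform good graph by Lemma 13 and relabel it uniformly at random. The result equals any given d-regular graph G with probability

$$\frac{a(G)}{\#\{\text{good graphs}\}}.$$

We accept G with probability 1/(2a(G)), and otherwise repeat. The accepted graph is exactly uniform among all d-regular graphs, and each repetition succeeds with probability at least 1/2.

We do not know a(G), but we can toss a (1 − a(G))-coin in time O(n²) by relabelling G at random and testing whether the result is good. By Lemma 11 this coin has bias at most 1/8, for every G. Lemma 4 therefore gives a 2(1 − a(G))-coin in expected time O(n²).

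Now use a geometric series, as in [16]. Draw h ≥ 0 with probability 2^{−h−1}, toss this coin h times, and accept if every toss is heads. The acceptance probability is

$$\sum_{h\ge0}2^{-h-1}\big(2(1-a(G))\big)^h=\frac1{2a(G)}.$$

The expected number of tosses is 1, so the total expected time is O(n²) = O(nd). This proves Theorem 1. ∎
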